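\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\title[The anisotropic Signorini problem]{Optimal Regularity, and its Failure, for the Anisotropic Signorini Problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{$2020$ {\it Mathematics Subject Classification.\/} Primary 35R35, Secondary 35B65, 35J57, 74M15.}

\def\R{\mathbb{R}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\bp{\mathbf{p}}
\def\bq{\mathbf{q}}
\def\bh{\mathbf{h}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\bc{\mathbf{c}}
\def\bn{\mathbf{n}}
\def\br{\mathbf{r}}
\def\bP{\mathbf{P}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\sgn{\operatorname{sgn}}
\def\pf{\noindent\textsl{Proof:} }
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}

\begin{document}

\begin{abstract}
We prove $C^{1,1/2}$ regularity for the Signorini problem for anisotropic and inhomogeneous bodies with curved boundary. The coefficients need only be $C^{0,\alpha}$ with $\alpha>1/2$. The tensor at the boundary is required to lie in an open set which, in three dimensions, contains every tensor with a convex contact symbol. The free boundary is a $C^{1,\alpha-1/2}$ graph near regular points.

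We also show that some condition on the tensor is necessary. There is a constant coefficient elliptic system in three dimensions, and a homogeneous elastic material in some higher dimension, for which the Signorini problem has a solution that is not $C^1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $D\subset\R^n$, $n\ge2$, be a domain and let $x^0\in\partial D$. We study functions that minimize
$$
J(\bu)=\int_D A(x)\nabla\bu\cdot\nabla\bu-2\,\bb\cdot\bu
$$
in the convex set
$$
K=\big\{\bu\in W^{1,2}(D;\R^N);\ \bu\cdot\bn\ge g\textrm{ on }\partial D\big\},
$$
with respect to perturbations supported in $B_1(x^0)$. Here $\bn$ is a field of unit vectors, and $A(x)$ is a \emph{tensor}, that is, a symmetric linear map on $N\times n$ matrices. If $\nu$ is the outer normal, the Euler-Lagrange equations are
$$
\begin{array}{ll}
-\operatorname{div}(A\nabla\bu)=\bb & \textrm{in }D,\\
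(A\nabla\bu)\nu=f\bn & \textrm{on }\partial D,\\
f\ge0,\quad \bu\cdot\bn\ge g,\quad f\,(\bu\cdot\bn-g)=0 & \textrm{on }\partial D.
\end{array}
$$
The free boundary $\Gamma$ is the boundary of $\{\bu\cdot\bn>g\}$ in $\partial D$.

We call $A$ an \emph{elasticity tensor} if $N=n$ and $A\nabla\bu\cdot\nabla\bu$ is a positive definite form in the strain $e(\bu)=\frac12(\nabla\bu+\nabla\bu^T)$. With $\bn=-\nu$ we then have Signorini's model of an elastic body in frictionless contact with a rigid foundation, and $f$ is the contact pressure.

\medskip
\noindent{\bf Mathematical Background:} Existence goes back to Fichera \cite{Fic}. Kinderlehrer \cite{Kin} studied regularity in the plane. Schumann \cite{Sch} proved $C^{1,\beta}$ regularity for the Lam\'e system by passing to a scalar pseudodifferential inequality on the boundary. For the scalar problem, the optimal $C^{1,1/2}$ regularity and the regularity of the free boundary were obtained in \cite{AC} and \cite{ACS}. R\"uland and Shi \cite{RS1} extended these results to scalar equations with H\"older coefficients.

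Andersson \cite{And} proved $C^{1,1/2}$ regularity for the Lam\'e system, and showed that the free boundary is $C^{1,\beta}$ near regular points. R\"uland and Shi \cite{RS2} then showed that this problem is equivalent to the obstacle problem for the half-Laplacian. This gave them body forces in $L^p$, $p>2n$, higher regularity of the regular free boundary, and the structure of the singular set. Both papers treat a homogeneous and isotropic body with a flat boundary; it is remarked in \cite{And} that curved boundaries can be handled by perturbation. We know of no optimal regularity result for anisotropic or inhomogeneous bodies.

For an anisotropic body the half-Laplacian is replaced by an operator whose kernel may change sign. The theory of nonlocal obstacle problems in \cite{CRS}, \cite{FRS} and \cite{RW} concerns translation invariant operators with non-negative kernels. It starts from a semiconvexity estimate that is not available for our solutions.

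To describe the boundary operator, let $\mathcal A$ be the open set of constant tensors for which there is $\lambda>0$ with
\begin{equation}\label{coer}
\int_{\R^n_+}A\nabla\phi\cdot\nabla\phi\ge\lambda\int_{\R^n_+}|\nabla\phi|^2\qquad\textrm{for all }\phi\in C_c^\infty(\R^n;\R^N).
\end{equation}
It contains the positive definite tensors and, by Korn's inequality, the elasticity tensors. Put $d=n-1$. The \emph{contact symbol} of $A\in\mathcal A$ is, for $\xi\in\R^d\setminus\{0\}$,
\begin{equation}\label{symbol}
m_A(\xi)=\min\Big\{\int_0^\infty AD_\xi V\cdot\overline{D_\xi V}\,dt;\ V\in W^{1,2}(\R_+;\mathbb C^N),\ V^N(0)=1\Big\},
\end{equation}
where $D_\xi V=iV\otimes\xi+V'\otimes e_n$. It is smooth, even, positive and homogeneous of degree one.

\begin{defi}
A tensor $A\in\mathcal A$ is of \emph{L\'evy type} if
$$
m_A(\xi)=\int_{S^{d-1}}|\xi\cdot\theta|\,k(\theta)\,d\theta
$$
for some bounded even function $k\ge0$.
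\end{defi}

When $n=3$ we have $4k(\theta+\pi/2)=m_A''(\theta)+m_A(\theta)$ on the unit circle. So in three dimensions $A$ is of L\'evy type exactly when $m_A$ is convex.

The paper has two parts. In Sections \ref{secconv}--\ref{secfb} we prove regularity. We show that global solutions of subquadratic growth have a convex trace if the tensor is of L\'evy type, and we classify them with a theorem of Ros-Oton and Weidner \cite{RW}. This is the only place where the sign of the kernel is used. The rest is done by compactness, and is therefore stable under perturbations of the tensor. The reduction to the boundary is Schumann's idea, and the linearization around half-space solutions is Andersson's. Blowing up at a worst scale is a device of Simon \cite{Sim}, used for obstacle problems in \cite{CRS}.

In Section \ref{seccounter} and Appendix 1 we construct a solution that is homogeneous of degree one on the boundary. For this degree the problem reduces to factoring a rational function in the unit disc, subject to twelve period conditions and two sign conditions.

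\medskip
\noindent\textbf{Main Regularity Theorem.} {\sl
Let $1/2<\alpha<1$ and $p=n/(1-\alpha)$. There is an open set $\mathcal G\subset\mathcal A$, containing every tensor of L\'evy type, with the following property.

Assume that $\partial D$, $\bn$ and $g$ are $C^{1,\alpha}$, that $A\in C^{0,\alpha}$ and that $\bb\in L^p$. Assume also that $A(x^0)\in\mathcal G$, in orthonormal coordinates in which $\nu(x^0)=-e_n$ and $\bn(x^0)$ is the last basis vector of $\R^N$. Then every minimizer satisfies
$$
\|\bu\|_{C^{1,1/2}(D\cap B_r(x^0))}\le C\big(\|\bu\|_{L^2(D)}+\|\bb\|_{L^p}+\|g\|_{C^{1,\alpha}}\big),
$$
where $r>0$ and $C$ depend only on $\alpha$, $D$, $x^0$, $A$ and $\bn$.}

\medskip
Under the same assumptions $\Gamma$ is a $C^{1,\alpha-1/2}$ graph near its regular points, see Theorem \ref{fbthm}. The assumption on $A(x^0)$ holds in the following cases.
\begin{enumerate}
\item $n=2$ and $A(x^0)\in\mathcal A$.
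\item The material is isotropic, with variable Lam\'e moduli, or transversely isotropic about the normal at $x^0$, and $\bn=-\nu$. The symbol is then $c|\xi|$. All materials sufficiently close to these are covered too.
\item $n=3$ and the contact symbol is convex.
\end{enumerate}
The set $\mathcal G$ also contains three-dimensional elasticity tensors whose symbol is not convex, so that the boundary operator has no maximum principle; see Appendix 2.

The second result shows that $\mathcal G$ cannot be replaced by $\mathcal A$. It applies even to systems that are coupled only through the constraint.

\medskip
\noindent\textbf{Counterexample Theorem.} {\sl
{\rm(i)} There are constant positive definite matrices $a_1,\dots,a_M$ such that
$$
\sum_{j=1}^M\int_{\R^3_+}a_j\nabla w_j\cdot\nabla w_j,\qquad w_1+\dots+w_M\ge0\textrm{ on }\{x_3=0\},
$$
has a local minimizer for which the boundary values of $w_1+\dots+w_M$ are homogeneous of degree one and not linear.

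{\rm(ii)} For some $n$ there is a constant elasticity tensor such that the Signorini problem in $\R^n_+$, with the constraint $u^n\ge0$, has a solution for which the boundary values of $u^n$ are homogeneous of degree one and not linear.

In particular these solutions are not differentiable at the origin.}

\medskip
We do not estimate the dimension in (ii). Whether $C^{1,1/2}$ regularity holds for \emph{every} elasticity tensor in $\R^3$ is not decided here.

\medskip
\noindent\textbf{Notation:}

\noindent $\Pi=\{x_n=0\}$ is identified with $\R^d$. We write $x=(x',x_n)$ and $B_r'=B_r\cap\Pi$.

\noindent $\|\bv\|_r=\big(|B_r^+|^{-1}\int_{B_r^+}|\bv|^2\big)^{1/2}$, and $\|\bv\|_{r,y}$ is the same norm on $B_r^+(y)$.

\noindent The \emph{trace} of a vector function $\bu$ is the scalar function $u=u^N|_\Pi$.

\noindent $L$ is the Fourier multiplier on $\R^d$ with symbol $m=m_A$.

\noindent The exponent $\alpha\in(1/2,1)$ is fixed. We pass to subsequences without relabelling.

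\section{Reduction to a Half Ball.}\label{secconv}

The set $\mathcal G$ will be the union, over all $A_0$ of L\'evy type, of the balls $\{|A-A_0|<\epsilon\}$. Here $\epsilon=\epsilon(A_0,\alpha)>0$ is chosen so small that Lemma \ref{constcoef} and Proposition \ref{decay} apply.

Normalize the sum of the three norms in the Main Regularity Theorem to be one. Flatten $\partial D$ by a $C^{1,\alpha}$ map whose derivative at $x^0$ is the identity. Replace $\bu$ by $O^T(\bu-g\bn)$, where $O$ is a $C^{1,\alpha}$ orthogonal matrix with last column $\bn$ and $O(x^0)=I$. Write the body force as the divergence of a field in $W^{1,p}\subset C^{0,\alpha}$ with zero normal component on $\Pi$. After a dilation, the variational inequality becomes
\begin{equation}\label{eq}
\int_{B_1^+}(A\nabla\bu+F\bu+G)\cdot\nabla\phi+\br\cdot\phi=\langle f,\phi^N\rangle\qquad\textrm{for }\phi\in C_c^\infty(B_1;\R^N),
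\end{equation}
\begin{equation}\label{sign}
u\ge0,\qquad f\ge0,\qquad\langle f,\eta u\rangle=0\quad\textrm{for }\eta\in C_c^\infty(B_1').
\end{equation}
Here $f\in H^{-1/2}_{loc}$, the coefficients $A,F,G$ are bounded in $C^{0,\alpha}$, and
$$
|A(x)-A_0|<\epsilon,\qquad|\br|\le C(1+|\bu|+|\nabla\bu|).
$$
Testing with $\eta^2\bu$ and dilating once more, we may assume that $\|\bu\|_{W^{1,2}(B_1^+)}\le C$.

\begin{defi}
Let $A\in\mathcal A$ be constant. A function $\bu\in W^{1,2}_{loc}$ is an \emph{$(A,G)$-solution} if it satisfies \eqref{eq} and \eqref{sign} with $F=0$ and $\br=0$. If also $G=0$, it is an \emph{$A$-solution}.

An \emph{equilibrium} is a function that satisfies \eqref{eq} with $F=G=0$ and $\br=0$, for some $f$ of any sign. We call $f$ its \emph{pressure}. An affine equilibrium with zero trace and zero pressure is \emph{neutral}.
\end{defi}

By \eqref{coer} the map $\bc\mapsto A(\bc\otimes e_n)e_n$ is invertible. Hence an affine equilibrium is determined by its values on $\Pi$ and its constant pressure, and both can be prescribed freely. Adding a neutral function to a solution gives a solution.

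\section{Weak Regularity.}

\begin{lem}\label{cacc}
If $\bu$ is an $(A,G)$-solution and $\bP$ is an $A$-solution in $B_{2r}^+$, then $\bv=\bu-\bP$ satisfies
$$
\|\nabla\bv\|_r\le C\big(r^{-1}\|\bv\|_{2r}+\|G\|_{2r}\big).
$$
The same estimate, with $G=0$, holds for any equilibrium $\bv$ whose pressure annihilates $\eta v$ for all cut-off functions $\eta$.
\end{lem}
\pf Let $h$ be the pressure of $\bP$. By \eqref{sign},
$$
\int(A\nabla\bv+G)\cdot\nabla(\eta^2\bv)=-\langle f,\eta^2P\rangle-\langle h,\eta^2u\rangle\le0.
$$
Now use \eqref{coer} and the identity
\begin{equation}\label{ident}
A\nabla(\eta\bv)\cdot\nabla(\eta\bv)=A\nabla\bv\cdot\nabla(\eta^2\bv)+A(\bv\otimes\nabla\eta)\cdot(\bv\otimes\nabla\eta).
\end{equation}
The second statement has the same proof.\qed

\medskip
For an equilibrium with zero trace, or with zero pressure, the lemma applies to all tangential difference quotients. The equation then controls the normal derivatives. This gives the usual estimates for all derivatives, and the following \emph{linear Liouville theorem}: such an equilibrium in $\R^n_+$ is affine if $\|\bv\|_R=O(R^\sigma)$ for some $\sigma<2$.

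\begin{lem}\label{comp}
Let $A_k\to A_0$ and let $G_k\to0$ locally uniformly. Let $\bu_k$ be $(A_k,G_k)$-solutions in half balls that exhaust $\R^n_+$. Let $\bP_k$ be $A_k$-equilibria with continuous traces $P_k$ and pressures $h_k$. Assume that $\bv_k=\bu_k-\bP_k\rightharpoonup\bv$ in $W^{1,2}_{loc}$. Then $\bv$ is an $A_0$-equilibrium. Moreover, for an open set $U\subset\Pi$:
\begin{enumerate}
\item[(a)] If $P_k=0$ and $h_k\to+\infty$ locally uniformly in $U$, then $v=0$ in $U$.
\item[(b)] If $h_k=0$ and $P_k\to+\infty$ locally uniformly in $U$, then the pressure of $\bv$ vanishes in $U$.
\item[(c)] If $\bP_k=0$, then $\bv$ is an $A_0$-solution.
\end{enumerate}
\end{lem}
\pf The equation passes to the limit, and $f_k-h_k$ converges weakly in $H^{-1/2}_{loc}$ to the pressure $f$ of $\bv$. For $0\le\eta\in C_c^\infty(U)$ the numbers $\langle f_k-h_k,\eta v_k\rangle$ are bounded.

In case (a) they equal $-\int\eta h_kv_k$, and $v_k=u_k\ge0$. So $\int\eta v_k\to0$. In case (b) they equal $-\langle f_k,\eta P_k\rangle$, and $f_k\ge0$. So $\langle f_k,\eta\rangle\to0$.

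In case (c) we have $v\ge0$ and $f\ge0$. By \eqref{ident}, \eqref{coer} and weak lower semicontinuity, $\langle f,\eta^2v\rangle\le\liminf\langle f_k,\eta^2v_k\rangle=0$ for every cut-off function $\eta$.\qed

\section{Global Solutions, part 1. \\ Reduction to the Boundary.}

In this section $A$ is any tensor in $\mathcal A$. By Plancherel's theorem and \eqref{coer}, the form in \eqref{symbol} is coercive on $W^{1,2}(\R_+)$. So its Euler-Lagrange system has exactly one decaying solution for each value of $V(0)$, and this solution depends smoothly on $\xi\ne0$ and $A$.

By translation invariance the solution is $e^{tT(\xi)}V(0)$. The matrix $T(\xi)$ is homogeneous of degree one, and its eigenvalues have negative real part. Let $\ba(\xi)$ be the value at $t=0$ of the minimizer in \eqref{symbol}, and put
$$
Z_\xi(x)=(x'\cdot\xi)I-ix_nT(\xi).
$$
Then $e^{iZ_\xi}\ba(\xi)$ is a complex equilibrium with trace $e^{ix'\cdot\xi}$ and pressure $m(\xi)e^{ix'\cdot\xi}$.

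The spectrum of $Z_\xi(x)$ lies in the upper half plane when $x_n>0$. If $\varphi$ is holomorphic there, then $\nabla'\varphi(Z_\xi)=\varphi'(Z_\xi)\xi$ and $\partial_n\varphi(Z_\xi)=-iT\varphi'(Z_\xi)$. So the algebraic identities for $T$ and $\ba$ that make $e^{iZ_\xi}\ba$ an equilibrium also show, for $\varphi=z^{1/2}$, $z^{3/2}$, $z$ and $z\log z$, that
\begin{equation}\label{wave}
\begin{array}{l}
\varphi(Z_\xi)\ba(\xi)\textrm{ is a complex equilibrium}\\
\textrm{with trace }\varphi(x'\cdot\xi)\textrm{ and pressure }-i\,m(\xi)\varphi'(x'\cdot\xi).
\end{array}
\end{equation}
These functions belong to $W^{1,2}_{loc}$, and they are smooth off the edge $\{x'\cdot\xi=x_n=0\}$, which has zero capacity. Formula \eqref{wave} is a version of Stroh's formalism \cite{Str}.

\begin{defi}
We put $\bp^\xi=\bp^\xi_A=\re\big[Z_\xi^{3/2}\ba(\xi)\big]$ and $\bp^0=0$. For $\zeta\in\R^d$ we write $\dot\bp^\xi_\zeta=\zeta\cdot\nabla_\xi\bp^\xi$.
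\end{defi}

By \eqref{wave}, $\bp^\xi$ is an $A$-solution with trace $(x'\cdot\xi)_+^{3/2}$ and pressure $\frac32m(\xi)(x'\cdot\xi)_-^{1/2}$. It is $C^{1,1/2}$ in $x$, and homogeneous of degree $3/2$ in each of $x$ and $\xi$. The functions $\bp^\xi$ and $\dot\bp^\xi_\zeta$ are jointly continuous in $x$, $\xi\ne0$ and $A$.

\begin{lem}\label{bdry}
Let $\bv$ be an equilibrium in $\R^n_+$ with pressure $f$, and assume that $\|\bv\|_R+R\|\nabla\bv\|_R=O(R^\sigma)$ as $R\to\infty$. Then $\hat f=m\hat v$ in $\R^d\setminus\{0\}$. If $\sigma<1$, then $Lv=f$ in the sense of distributions.
\end{lem}
\pf For a Schwartz function $\phi$ let
$$
\bw=(2\pi)^{-d}\int e^{iZ_\xi}\ba(\xi)\hat\phi(\xi)\,d\xi.
$$
This is an equilibrium with trace $\phi$ and pressure $L\phi$. A dyadic decomposition in $\xi$ gives $|\nabla^j\bw|\le C(1+|x|)^{-d-j}$ for $j=0,1$. If $\hat\phi=0$ near the origin, then $\bw$ and $\nabla\bw$ decay rapidly.

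Let $\eta_R$ be a standard cut-off function for $B_R$. Test the equation for $\bv$ with $\eta_R\bw$ and the equation for $\bw$ with $\eta_R\bv$. By the symmetry of $A$,
$$
\Big|\langle f,\eta_R\phi\rangle-\int_\Pi\eta_Rv\,L\phi\Big|\le\frac CR\int_{B_{2R}^+\setminus B_R}|\nabla\bv||\bw|+|\bv||\nabla\bw|.
$$
The right side is $O(R^{\sigma-1})$, and it tends to zero for every $\sigma$ if $\hat\phi=0$ near the origin.\qed

\medskip
Next we solve the problem obtained by linearizing at $\bp^\xi$.

\begin{lem}\label{mixed}
Let $|e|=1$ and $0<\delta<1/2$. Let $\bv$ be an equilibrium in $\R^n_+$ whose trace vanishes in $\{x'\cdot e<0\}$ and whose pressure vanishes in $\{x'\cdot e>0\}$. If
$$
\|\bv\|_R\le C\max(R^{1+\delta},R^{1+\alpha})\qquad\textrm{for all }R>0,
$$
then $\bv=\dot\bp^e_\zeta$ for some $\zeta\in\R^d$.
\end{lem}
\pf Take $e=e_1$, and write $x''=(x_2,\dots,x_d)$ and $\bq=\re[Z_{e_1}^{1/2}\ba(e_1)]$. Call an equilibrium with the two vanishing properties \emph{mixed}.

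The pressure of a mixed equilibrium annihilates $\eta v$, since a small translation moves the support of $\eta v$ into $\{x_1>0\}$. So Lemma \ref{cacc} applies to it and to its difference quotients in $x''$. The functions $\bq$, $\bp^{e_1}$ and $\dot\bp^{e_1}_\zeta$ are mixed. For the last one, apply Lemma \ref{cacc} to the difference quotients in $\xi$.

\textbf{Claim:} {\sl A mixed equilibrium $\bw$ that is independent of $x''$ and satisfies $\|\bw\|_R=O(R^{1+\alpha})$ has the form $a\bq+b\bp^{e_1}+\ell$, with $\ell$ neutral.}

\textsl{Proof of the Claim:} We use the Wiener-Hopf method, see \cite{Esk}. The trace $w$ and the pressure $f$ are tempered distributions of $x_1$, supported in $[0,\infty)$ and $(-\infty,0]$. So $\hat w(t)$ is holomorphic for $\im t<0$ and $\hat f(t)$ for $\im t>0$, with bounds of the form $C(1+|t|)^j|\im t|^{-j}$. By Lemma \ref{bdry},
$$
m(e_1)(t-i0)^{1/2}\hat w=(t+i0)^{-1/2}\hat f\qquad\textrm{on }\R\setminus\{0\}.
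$$
The two sides therefore define one holomorphic function in $\mathbb C\setminus\{0\}$. Its logarithm of modulus is subharmonic and $\log|\im t|$ is locally integrable, so it grows at most like a power at $0$ and at $\infty$. Thus it is a Laurent polynomial.

It follows that $w$ is a finite sum of distributions $c_j(x_1)_+^{j+1/2}$, $j\in\mathbb Z$. Since $w\in L^2_{loc}$ and $\alpha<1$, only $j=0$ and $j=1$ occur. For suitable $a$ and $b$, the function $\bw-a\bq-b\bp^{e_1}$ has zero trace and is therefore affine. Its pressure vanishes in $\{x_1>0\}$, so it is neutral. This proves the claim.

\medskip
The derivatives of $\bv$ of order $j$ in $x''$ are mixed and have $\|\cdot\|_R=O(R^{1+\alpha-j})$. They vanish for large $j$, so $\bv$ is a polynomial in $x''$. Its derivatives of top order are independent of $x''$. By the claim they cannot tend to zero in the mean, so the degree is at most one.

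Applying the claim again, $\partial_j\bv=a_j\bq+\bc_j$ for $2\le j\le d$, with neutral constants $\bc_j$. For $\zeta\perp e_1$, the function $\dot\bp^{e_1}_\zeta-\frac32(x'\cdot\zeta)\bq$ is independent of $x''$. Take $\zeta_j=\frac23a_j$, and let $\ell_0$ be a neutral function with $\partial_j\ell_0=\bc_j$. The claim applies to $\bv-\dot\bp^{e_1}_\zeta-\ell_0$ and gives
$$
\bv=\dot\bp^{e_1}_\zeta+a\bq+b\bp^{e_1}+\ell.
$$
The bound for small $R$ forces $a=0$ and $\ell=0$. Finally $\bp^{e_1}=\frac23\dot\bp^{e_1}_{e_1}$.\qed

\section{Global Solutions, part 2. \\ Convexity and Classification.}

For a tensor of L\'evy type,
$$
Lw(x)=\frac2\pi\,\textrm{p.v.}\int_{\R^d}\big(w(x)-w(x+y)\big)\frac{k(y/|y|)}{|y|^{d+1}}\,dy.
$$
Write $\Delta_hw=w(\cdot+h)-w$. We need the following case of \cite[Theorem 1.2]{RW}. For $k$ bounded below it is \cite[Theorem 4.1]{CRS}.

\medskip
\noindent\textbf{Theorem (Ros-Oton and Weidner).} {\sl Let $L$ be as above, with $k\ge0$ even, bounded and not identically zero. Let $u\ge0$ be convex in $\R^d$, with $0\in\partial\{u>0\}$. Assume that $L(\nabla u)=0$ and $L(\Delta_hu)\ge0$ in $\{u>0\}$ in the sense of distributions, for all $h$. Assume that $|\nabla u|\le C(1+|x|)^\alpha$ for some $\alpha\in(1/2,1)$. Then $u=(x\cdot\xi)_+^{3/2}$ for some $\xi\in\R^d$.}

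\medskip
The case $d=1$ follows from the case $d=2$ by adding a variable. To apply the theorem we must prove convexity, starting from integral bounds only.

\begin{prop}\label{class}
Let $A$ be of L\'evy type, and let $\bu$ be an $A$-solution in $\R^n_+$ with $\|\bu\|_R=O(R^{1+\alpha})$. Then $\bu$ is affine, or $\bu=\ell+\bp^\xi(\cdot-y)$ with $\ell$ neutral, $\xi\ne0$ and $y\in\Pi$.
\end{prop}
\pf \textbf{Step 1:} {\sl Subsolutions.} Let
$$
\omega_t(x)=t(t^2+|x|^2)^{-(d+1)/2},\qquad|w|_t=\int_{\R^d}|w|\,\omega_t.
$$
Apply Lemma \ref{cacc} to $\bu$ and $0$, and then to $\bu$ and its translates. For $h\in\Pi$ and $R\ge1+|h|$ we get
$$
\|\Delta_h\bu\|_R+R\|\nabla\Delta_h\bu\|_R\le C|h|R^\alpha.
$$
With the equation this gives $\bu\in W^{2,2}_{loc}$, so $f\in L^2_{loc}$ and $fu=0$ almost everywhere. By the trace inequality and Lemma \ref{bdry},
\begin{equation}\label{diff}
|\Delta_hu|_t\le C|h|t^\alpha\quad\textrm{for }t\ge1+|h|,\qquad L\Delta_hu=\Delta_hf.
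\end{equation}

Let $\mathcal S$ be the class of $w\ge0$ with $|w|_1<\infty$ and $Lw\le0$. Since $k\ge0$, Kato's inequality $Lw^+\le1_{\{w>0\}}Lw$ holds whenever $|w|_1<\infty$ and $Lw\in L^1_{loc}$. Where $\Delta_hu>0$ we have $f(\cdot+h)=0$, and so $L\Delta_hu\le0$. Hence $(\Delta_hu)^+\in\mathcal S$. In the same way $(\Delta_hu)^-\in\mathcal S$, and
$$
w_h=\big(2u-u(\cdot+h)-u(\cdot-h)\big)^+\in\mathcal S.
$$

\textbf{Step 2:} {\sl Two estimates in $\mathcal S$.} Let $E_t=e^{-tL}$. Its kernel $\kappa_t$ is non-negative because $k\ge0$. Since $m$ is smooth and homogeneous, $|\nabla^j\kappa_t|\le C_jt^{-j}\omega_t$. We also have $\omega_s*\omega_t\le C\omega_t$ for $s\le t$.

If $|\phi|+|\nabla^2\phi|\le\omega_1$, then $|L\phi|\le C\omega_1$. In particular $|L\omega_t|\le Ct^{-1}\omega_t$. It also follows that, for $w\in\mathcal S$, we may test $Lw\le0$ with translates of $\kappa_t$, after cutting them off. So $E_tw$ increases with $t$, and
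\begin{equation}\label{mean}
w(x)\le E_tw(x)\le C|w|_t\qquad\textrm{for a.e. }|x|\le t.
\end{equation}
Because $E_sw-w$ has a sign, for $s\le t$ we have
$$
|E_sw-w|_t=\int w\,(E_s\omega_t-\omega_t)\le C\frac st|w|_t.
$$
Moreover $|\Delta_hE_sv|_t\le C|h|s^{-1}|v|_t$ for any $v$, if $|h|\le s\le t$. Let $s_j=2^j|h|$ and $t=s_J$, and write
$$
w=(w-E_{s_0}w)-\sum_{j=0}^{J-1}E_{s_j}(E_{s_j}w-w)+E_tw.
$$
After applying $\Delta_h$, each term has norm at most $C|h|t^{-1}|w|_t$. Therefore
\begin{equation}\label{gain}
|\Delta_hw|_t\le C(J+2)\frac{|h|}t|w|_t.
\end{equation}

\textbf{Step 3:} {\sl Conclusion.} By \eqref{diff} and \eqref{mean}, $|\nabla u|\le C(1+|x|)^\alpha$. Applying \eqref{gain} to $(\Delta_hu)^\pm$ gives
$$
|w_h|_t\le C(h)\,t^{\alpha-1}\log t\to0\qquad\textrm{as }t=2^J|h|\to\infty.
$$
Then $w_h=0$ by \eqref{mean}, so $u$ is convex.

If $u\equiv0$ or $u>0$ everywhere, the linear Liouville theorem shows that $\bu$ is affine. Otherwise choose $y\in\partial\{u>0\}$. In $\{u>0\}$ we have $L\Delta_hu=f(\cdot+h)\ge0$ and $L\nabla u=\nabla f=0$. By the theorem above, $u=((x'-y)\cdot\xi)_+^{3/2}$. So $\bu-\bp^\xi(\cdot-y)$ has zero trace and is affine. Its pressure vanishes in $\{u>0\}$, so it is neutral.\qed

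\section{H\"older Continuity of the Gradient.}

From here until the end of Section \ref{secfb}, $A_0$ is a fixed tensor of L\'evy type.

\begin{lem}\label{constcoef}
There are $\epsilon>0$ and $C$ such that, if $|A-A_0|<\epsilon$ and $\bh$ is an $A$-solution in $B_1^+$, then for $r\le1/2$
$$
\|\nabla\bh\|_r\le C\|\nabla\bh\|_1,\qquad\min_{X\in\R^{N\times n}}\|\nabla\bh-X\|_r\le Cr^{1/4}\|\nabla\bh\|_1.
$$
\end{lem}
\pf Let $\mathcal L_r$ be the set of affine $A$-solutions in $B_r^+$. Each of them has either zero trace and non-negative pressure, or zero pressure and a trace that is non-negative in $B_r'$. Put $E(r)=\min_{\ell\in\mathcal L_r}\|\bh-\ell\|_r$. We will show that
\begin{equation}\label{excess}
E(r)\le Cr^{5/4}E(1)\qquad\textrm{for }0<r\le1.
\end{equation}
This is enough. Indeed, the mean value of $\bh$ over $B_1'$ belongs to $\mathcal L_1$, so $E(1)\le C\|\nabla\bh\|_1$. Summing over dyadic scales bounds the gradients of the minimizing $\ell$ by $C\|\nabla\bh\|_1$. Lemma \ref{cacc} then gives both estimates.

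If \eqref{excess} fails, there are $A_k\to A_0$, solutions $\bh_k$ and radii $s_k$ with $E_k(s_k)>ks_k^{5/4}E_k(1)$. Choose $r_k\in[s_k,1]$ at which $r^{-5/4}E_k(r)$ is at least half of its supremum over $[s_k,1]$. Since $E_k(r)\le r^{-n/2}E_k(1)$, we have $r_k\to0$. The functions $\bu_k=\bh_k(r_k\cdot)/E_k(r_k)$ satisfy
$$
E(1)=1,\qquad E(R)\le2R^{5/4}\quad\textrm{for }1\le R\le1/r_k.
$$
Let $\ell_{k,R}$ be minimizing at scale $R$, and put $\ell_k=\ell_{k,1}$. Summing over dyadic scales gives $\|\ell_{k,R}-\ell_k\|_R\le CR^{5/4}$. By Lemma \ref{cacc}, applied to $\bu_k-\ell_{k,R}$, we have $\bu_k-\ell_k\to\bv$ weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$, with $\|\bv\|_R\le CR^{5/4}$.

Let $P_k$ and $h_k$ be the trace and the pressure of $\ell_k$. For an affine $A_0$-equilibrium $\ell$, let $\ell^{(k)}$ be the affine $A_k$-equilibrium with the same values on $\Pi$ and the same pressure. Then $\ell^{(k)}\to\ell$. There are three cases.

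\textbf{Case 1:} {\sl $h_k\to\infty$.} By Lemma \ref{comp}(a), $\bv$ has zero trace and is therefore affine. For large $k$ we have $\ell_k+\bv^{(k)}\in\mathcal L_1$. This contradicts $E(1)=1$.

\textbf{Case 2:} {\sl $P_k(0)\to\infty$.} The trace of $\ell_{k,R}$ is non-negative in $B_R'$, so $P_k\ge-C(R)$ there. In $B'_{R/2}$ we get
$$
P_k(x')=\tfrac12\big(P_k(0)+P_k(2x')\big)\to\infty.
$$
By Lemma \ref{comp}(b), $\bv$ has zero pressure and is affine. Again $\ell_k+\bv^{(k)}\in\mathcal L_1$ for large $k$, a contradiction.

\textbf{Case 3:} {\sl $h_k$ and $P_k(0)$ are bounded.} Since $|\nabla P_k|\le P_k(0)$, we can subtract neutral functions from $\bu_k$ and assume that $\ell_k$ is bounded. By Lemma \ref{comp}(c), $\bu_k$ converges to an $A_0$-solution $\bu$ with $\|\bu\|_R=O(R^{5/4})$. It is affine by Proposition \ref{class}. Then $\bu^{(k)}\in\mathcal L_1$, which contradicts $E(1)=1$.\qed

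\begin{prop}\label{c1delta}
There is $\delta=\delta(n)\in(0,1/2)$ such that a solution of \eqref{eq} and \eqref{sign}, normalized as in Section \ref{secconv}, satisfies $\|\bu\|_{C^{1,\delta}(B_{3/4}^+)}\le C$.
\end{prop}
\pf Fix $y\in B'_{7/8}$ and let $\Theta(R)=\int_{B_R^+(y)}1+|\bu|^2+|\nabla\bu|^2$. Let $\bar G$ be the mean value of $F\bu+G$ over $B_R^+(y)$. Let $\bh$ be the $(A(y),\bar G)$-solution in $B_R^+(y)$ that equals $\bu$ on the curved boundary. It exists by \eqref{coer}.

Use each of $\bu$ and $\bh$ as a competitor in the variational inequality for the other. By \eqref{coer} and Poincar\'e's inequality,
$$
\int_{B_R^+(y)}|\nabla(\bu-\bh)|^2\le CR^{2\alpha}\Theta(R).
$$
Choose $\bc$ with $A(y)(\bc\otimes e_n)e_n=\bar Ge_n$. Then $|\bc|^2R^n\le C\Theta(R)$, and $\bh+x_n\bc$ is an $A(y)$-solution. Lemma \ref{constcoef} and Poincar\'e's inequality give, for $\rho\le R/2$,
$$
\Theta(\rho)\le C\big((\rho/R)^n+R^{2\alpha}\big)\Theta(R),
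$$
$$
\min_X\int_{B_\rho^+(y)}|\nabla\bu-X|^2\le C\big((\rho/R)^{n+1/2}+R^{2\alpha}\big)\Theta(R).
$$
By the standard iteration lemma \cite[Chapter III]{Gia}, the first inequality implies $\Theta(R)\le C_\sigma R^{n-\sigma}$ for every $\sigma>0$. In the second we take $\rho=R^{1+1/(2n)}$ and $\sigma=1/(8n)$. As $2\alpha>1$, the right side is at most $C\rho^nR^{1/(8n)}$.

Balls contained in $B_1^+$ are treated in the same way, with the interior estimates for linear systems in place of Lemma \ref{constcoef}. The result follows from Campanato's criterion.\qed

\section{Decay of the Solution.}

\begin{prop}\label{decay}
There are $\epsilon>0$ and $C$ with the following property. Let $|A-A_0|<\epsilon$, and let $\bu$ be an $(A,G)$-solution in $B_1^+$ with
$$
|G(x)|\le|x|^\alpha,\qquad\|\bu\|_r\le r^{1+\delta}\quad\textrm{for }0<r\le1.
$$
Then there is $\xi$ with $|\xi|\le C$ such that $\|\bu-\bp_A^\xi\|_r\le Cr^{1+\alpha}$ for $0<r\le1$.
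\end{prop}
\pf Let $E(r)=\min_\xi\|\bu-\bp^\xi\|_r$, and let $\bP_r$ be a minimizing $\bp^\xi$. By homogeneity,
\begin{equation}\label{drift}
\|\bP_r-\bP_s\|_1\le Cr^{-3/2}\big(E(r)+E(s)\big)\qquad\textrm{for }r/2\le s\le r.
\end{equation}
It is enough to prove that $E(r)\le Cr^{1+\alpha}$. For then, since $\alpha>1/2$, the functions $\bP_r$ converge to some $\bp^\xi$ at the rate $r^{\alpha-1/2}$.

Assume instead that $A_k\to A_0$ and $E_k(s_k)>ks_k^{1+\alpha}$ for some solutions and radii $s_k$. Put
$$
w_k(r)=\max\big(r^{1+\alpha},\,s_k^{\alpha-\delta}r^{1+\delta}\big),\qquad w(R)=\max\big(R^{1+\alpha},R^{1+\delta}\big).
$$
Then $w_k(Rr)\le w(R)w_k(r)$. The supremum of $E_k/w_k$ over $(0,1]$ is larger than $k$, and it is finite because $E_k(r)\le r^{1+\delta}$. Choose $r_k$ at which $E_k/w_k$ is at least half of the supremum. Then $E_k(r_k)\ge\frac k2r_k^{1+\alpha}$, and so $r_k\to0$.

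Rescale by $r_k$ and divide by $E_k(r_k)$. We obtain $(A_k,G_k)$-solutions $\bu_k$ with
$$
|G_k|\le\tfrac2k|x|^\alpha,\qquad E(1)=1,\qquad E(R)\le2w(R)\quad\textrm{for }0<R\le1/r_k.
$$
Let $\bp^{\xi_k}_{A_k}$ be minimizing at scale one, and put $\bv_k=\bu_k-\bp_{A_k}^{\xi_k}$. We sum \eqref{drift} over the dyadic scales between $1$ and $R$. Since $\delta<1/2<\alpha$, this gives
$$
\|\bv_k\|_R\le Cw(R)\qquad\textrm{for }0<R\le1/r_k.
$$
By Lemma \ref{cacc}, $\bv_k\to\bv$ weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$. In particular $\|\bv\|_1=1$.

\textbf{Case 1:} {\sl $\xi_k$ is bounded.} By Lemma \ref{comp}(c), $\bu_k$ converges to an $A_0$-solution $\bu$ with $\|\bu\|_R\le Cw(R)$. Proposition \ref{class} applies to $\bu$, and the bound for small $R$ shows that $\bu$ and $\nabla\bu$ vanish at the origin. If $\bu$ is affine, it is zero. Otherwise $y\cdot\xi=0$, because the trace and the pressure both vanish at the origin, and then $\ell=0$. In both cases $\bu=\bp^\xi_{A_0}$ for some $\xi$. Thus $\|\bu_k-\bp^\xi_{A_k}\|_1\to0$, which contradicts $E(1)=1$.

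\textbf{Case 2:} {\sl $|\xi_k|\to\infty$ and $\xi_k/|\xi_k|\to e$.} We apply Lemma \ref{comp}(a) in relatively compact subsets of $\{x'\cdot e<0\}$, and Lemma \ref{comp}(b) in those of $\{x'\cdot e>0\}$. It follows that $\bv$ satisfies the assumptions of Lemma \ref{mixed} for $A_0$. So $\bv=\dot\bp^e_\zeta$ for some $\zeta$.

On the other hand, $\xi_k$ is minimizing. Hence $\bv_k$ is orthogonal in $L^2(B_1^+)$ to
$$
|\xi_k|^{-1/2}\dot\bp^{\xi_k}_\zeta=\dot\bp_\zeta^{\xi_k/|\xi_k|},
$$
formed with the tensor $A_k$. These functions converge uniformly to $\bv$. So $\|\bv\|_1=0$, a contradiction.\qed

\section{Regularity of Solutions.}

\noindent\textsl{Proof of the Main Regularity Theorem:} Let $\bu$ be as in Section \ref{secconv}. By Proposition \ref{c1delta}, in $B_{3/4}^+$ the function $\br$ is bounded and $\tilde G=F\bu+G$ is bounded in $C^{0,\alpha}$. The pressure is continuous, and the boundary conditions hold pointwise.

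Let $y\in\Gamma\cap B_{5/8}$, and let $\ell_y$ be the first order Taylor polynomial of $\bu$ at $y$. At $y$ we have $u=0$, $\nabla'u=0$ and $f=0$. So $\ell_y$ has zero trace, and the constant matrix $A(y)\nabla\ell_y+\tilde G(y)$ has zero last column. Such a matrix does not contribute to \eqref{eq}. Hence $\bu-\ell_y$ is an $(A(y),G_y)$-solution, where
$$
G_y=(A-A(y))\nabla\bu+\tilde G-\tilde G(y)-\Big(\int_0^{x_n}\br(x',t)\,dt\Big)\otimes e_n.
$$
We have $|G_y|\le C|x-y|^\alpha$ and $|\bu-\ell_y|\le C|x-y|^{1+\delta}$. Proposition \ref{decay} gives $\xi(y)$ with $|\xi(y)|\le C$ and
\begin{equation}\label{expansion}
\big\|\bu-\ell_y-\bp^{\xi(y)}_{A(y)}(\cdot-y)\big\|_{r,y}\le Cr^{1+\alpha}\qquad\textrm{for }r\le1/8.
\end{equation}
In particular $\|\bu-\ell_y\|_{r,y}\le Cr^{3/2}$. Comparing two such estimates on a common half ball gives
\begin{equation}\label{jets}
|\nabla\bu(y)-\nabla\bu(y')|\le C|y-y'|^{1/2}\qquad\textrm{for }y,y'\in\Gamma\cap B_{5/8}.
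\end{equation}

Now let $x\in B_{1/2}^+$ and $\rho=\operatorname{dist}(x,\Gamma)$. In $B_\rho(x)\cap\Pi$, either $u>0$ everywhere or $u=0$ everywhere. So in $B_\rho(x)$ the function $\bu$ solves a linear problem, with zero pressure or zero trace, and the Schauder estimates apply \cite{ADN}, \cite{Gia}. If $\rho\ge1/16$, they bound the $C^{1,1/2}$ norm near $x$ directly.

Otherwise let $y\in\Gamma$ be a nearest point, and apply the estimates to $\bu-\ell_y$. This function solves the linear problem for the tensor $A(x)$, with the bounded term $\br$ and the divergence term $(A-A(y))\nabla\ell_y+\tilde G-\tilde G(y)$. The latter is bounded in $C^{0,\alpha}$ and vanishes at $y$. We obtain
$$
\rho^{-1/2}|\nabla\bu(x)-\nabla\bu(y)|+[\nabla\bu]_{C^{0,1/2}(B_{\rho/2}(x)\cap\R^n_+)}\le C.
$$
The second term controls $|\nabla\bu(x)-\nabla\bu(z)|$ when $|x-z|<\rho/2$. The first term and \eqref{jets} control it for the remaining $z$. Thus $\|\bu\|_{C^{1,1/2}(B_{1/2}^+)}\le C$, and we may change variables back.\qed

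\section{Free Boundary Regularity.}\label{secfb}

We keep the coordinates of Section \ref{secconv}. A point $y\in\Gamma$ is \emph{regular} if $\xi(y)\ne0$ in \eqref{expansion}.

\begin{thm}\label{fbthm}
Under the assumptions of the Main Regularity Theorem, let $y^0\in\Gamma\cap B_{1/2}$. If $y^0$ is not regular, then $\|\bu-\ell_{y^0}\|_{r,y^0}\le Cr^{1+\alpha}$. If $y^0$ is regular, then in a neighbourhood of $y^0$ all points of $\Gamma$ are regular and $\Gamma$ is an $(n-2)$-dimensional $C^{1,\alpha-1/2}$ graph.
\end{thm}
\pf The first statement is \eqref{expansion}. By \eqref{expansion}, Lemma \ref{cacc} and the trace inequality, the mean $L^2$ norm of $u-(\xi(y)\cdot(x'-y))_+^{3/2}$ over $B_r'(y)$ is at most $Cr^{1+\alpha}$.

Let $y,y'\in\Gamma$ be close to $y^0$, and put $r=2|y-y'|$ and $s=\xi(y')\cdot(y'-y)/r$. Comparing the two expansions and rescaling, we get
$$
\big\|(\xi(y)\cdot x')_+^{3/2}-(\xi(y')\cdot x'-s)_+^{3/2}\big\|_{L^2(B_1')}\le Cr^{\alpha-1/2}.
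$$
The map $(\xi,s)\mapsto(\xi\cdot x'-s)_+^{3/2}\in L^2(B_1')$ is continuous and injective on $\{|s|\le|\xi|/2\}$. Since $\xi(\cdot)$ is bounded, it follows that it is continuous on $\Gamma$. Where $\xi\ne0$, the map is $C^1$ with injective differential. So near a regular point $y^0$,
\begin{equation}\label{whitney}
|\xi(y)-\xi(y')|\le C|y-y'|^{\alpha-1/2},\qquad|\xi(y')\cdot(y-y')|\le C|y-y'|^{\alpha+1/2}.
\end{equation}

Let $e=\xi(y^0)/|\xi(y^0)|$. By \eqref{whitney}, near $y^0$ a line in $\Pi$ parallel to $e$ meets $\Gamma$ at most once.

The functions $r^{-3/2}(\bu-\ell_{y^0})(y^0+r\,\cdot)$ are bounded in $C^{1,1/2}$, so they converge in $C^1$ to $\bp^{\xi(y^0)}$. For small $r$ we therefore have $u>0$ on $B_r'(y^0)\cap\{(x'-y^0)\cdot e=r/2\}$. Likewise $f>0$, and hence $u=0$, on $B_r'(y^0)\cap\{(x'-y^0)\cdot e=-r/2\}$. So every line parallel to $e$ and close to $y^0$ meets $\Gamma$.

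Thus $\Gamma$ is a graph. By \eqref{whitney} it is differentiable with normal $\xi/|\xi|$, and this normal is $C^{0,\alpha-1/2}$.\qed

\section{A Solution that is not $C^1$.}\label{seccounter}

We work in $\R^3_+$, with polar coordinates $(r,\theta)$ on $\Pi$. Put $\xi(\psi)=(-\sin\psi,\cos\psi)$ and $\mu_A(\psi)=m_A(\xi(\psi))$. Functions of $\theta$ are regarded as functions of $z=e^{i\theta}$, and $H$ is the conjugation operator on the circle. A function is \emph{antiperiodic} if it changes sign under $\theta\mapsto\theta+\pi$. For the facts on Hardy spaces that we use, see \cite{Gar}.

Fix $\theta_1<\dots<\theta_5<\theta_1+\pi$, and call the points $\theta_j+\pi\mathbb Z$ \emph{nodes}. Put $z_j=e^{i\theta_j}$. With a fixed choice of sign, let
$$
\mathcal R=\pm\prod_{j=1}^5\frac1{\sin(\theta-\theta_j)}=\frac{cz^5}{\prod_j(z^2-z_j^2)},\qquad\chi=\sgn\mathcal R\ \textrm{ on the circle}.
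$$
Let $\rho$ be a holomorphic square root of $\mathcal R/z^5$ in the disc. It is even.

Let $\mathcal H$ be the space of even functions that are holomorphic in the disc and continuous in its closure, with the supremum norm. For $\gamma\in\mathcal H$ define
$$
\Psi=z^3\rho\,e^{-\gamma},\qquad\Phi=-iz^2\rho\,e^{\gamma},\qquad\mu=e^{2\re\gamma}.
$$
Both $\Psi$ and $\Phi$ belong to the Hardy spaces $H^q$, $q<2$. We have $\Phi\Psi=-i\mathcal R$, and $|\Phi|=\mu|\Psi|$ on the circle. Hence $\Phi=-i\chi\mu\overline\Psi$ there, that is,
\begin{equation}\label{rel}
\im\Phi=-\chi\mu\re\Psi,\qquad\re\Phi=-\chi\mu\im\Psi.
\end{equation}
Define $W$ and $Y$ by
$$
W''+W=\re\Psi,\qquad Y'=\re\Phi,\qquad W(\theta_1)=W'(\theta_1)=Y(\theta_1)=0.
$$
Since $\Psi$ is odd and $O(z^3)$, the function $W$ is antiperiodic. Since $\Phi$ is even and $\Phi(0)=0$, the function $Y$ is $\pi$-periodic. The \emph{periods} of $\gamma$ are
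$$
\mathcal P(\gamma)=\big(W(\theta_j),W'(\theta_j),Y(\theta_j)\big)_{j=2}^5\in\R^{12}.
$$

\begin{defi}\label{adm}
A function $\gamma\in\mathcal H$ is \emph{admissible} if
\begin{enumerate}
\item $\mathcal P(\gamma)=0$;
\item $\chi W>0$ and $Y>0$ away from the nodes;
\item $|s|^{1/2}\chi\re\Psi$ and $|s|^{1/2}\sgn(s)\re\Phi$ have positive one-sided limits as $s=\theta-\theta_j\to0$, for each $j$.
\end{enumerate}
\end{defi}

If $\tilde\gamma$ has zero periods and is close enough to an admissible $\gamma$, then $\tilde\gamma$ is admissible. Indeed, the signs in (3) persist in fixed neighbourhoods of the nodes, and with (1) they give (2) there. Elsewhere (2) follows from uniform convergence.

\begin{lem}\label{lift}
If $\gamma$ is admissible and $\mu_A=e^{2\re\gamma}$, then there is an $A$-solution in $\R^3_+$ with trace $r(1+\chi)W(\theta)$ and pressure $(1-\chi)Y(\theta)$.
\end{lem}
\pf Let $\varphi(z)=z+\frac{2i}\pi z\log z$. For real $s$,
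$$
\varphi(s)=|s|+\tfrac{2i}\pi s\log|s|,\qquad\varphi'(s)=\sgn s+\tfrac{2i}\pi(\log|s|+1).
$$
By \eqref{wave}, the function
$$
\bu=\frac12\re\int_0^\pi(\chi\re\Psi+i\im\Psi)(\psi)\;\varphi(Z_{\xi(\psi)})\,\ba(\xi(\psi))\,d\psi
$$
is an equilibrium in $W^{1,2}_{loc}$. Write $s=x'\cdot\xi(\psi)=r\sin(\theta-\psi)$. Using \eqref{rel}, we find that its trace and pressure are
$$
u=\frac12\int_0^\pi\chi\re\Psi\,|s|\,d\psi-\frac1\pi\int_0^\pi\im\Psi\;s\log|s|\,d\psi,
$$
$$
f=-\frac1\pi\int_0^\pi\im\Phi\;(\log|s|+1)\,d\psi-\frac12\int_0^\pi\chi\re\Phi\,\sgn s\,d\psi.
$$
The terms containing $\log r$ vanish, because $\Psi$ has no first harmonics and $\Phi$ has mean zero. So $u=rU(\theta)$ and $f=f(\theta)$.

On $(0,\pi)$, the kernel of $H$ is $\frac1\pi\cot(\theta-\psi)$ for $\pi$-periodic functions and $\frac1\pi/\sin(\theta-\psi)$ for antiperiodic ones. Also
$$
(\partial_t^2+1)(\sin t\log|\sin t|)=\frac1{\sin t}-2\sin t.
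$$
Therefore
$$
U''+U=\chi\re\Psi-H\im\Psi=(1+\chi)\re\Psi,
$$
$$
f'=-H\im\Phi-\chi\re\Phi=(1-\chi)\re\Phi.
$$
Since $W$, $W'$ and $Y$ vanish at the nodes, $(1+\chi)W$ and $(1-\chi)Y$ satisfy the same equations. So after adding an affine equilibrium, the trace and the pressure are as stated. They are non-negative, and their product is zero.\qed

\medskip
The trace in Lemma \ref{lift} is positive in five sectors and zero in the five opposite ones. In particular it is not linear. The next lemma is proved in Appendix 1.

\begin{lem}\label{exist}
For a suitable choice of the nodes and of the sign of $\mathcal R$, there is an admissible $\gamma_0$ that is $C^{0,1/2}$ in the closed disc.
\end{lem}

It remains to find a tensor with the right symbol. We first show that the periods can be corrected. The same strategy is used for the period problem of minimal surfaces, see \cite{AF}.

\begin{lem}\label{submersion}
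There are even polynomials $\gamma_1,\dots,\gamma_{12}$ such that $\tau\mapsto\mathcal P(\gamma_0+\sum\tau_i\gamma_i)$ is a diffeomorphism near $0\in\R^{12}$.
\end{lem}
\pf Let $I_j=(\theta_j,\theta_{j+1})$, where $\theta_6=\theta_1+\pi$. A non-trivial linear combination of the periods has the form
$$
\int_{\theta_1}^{\theta_6}\big(\kappa\re\Phi+\lambda\re\Psi\big)\,d\psi.
$$
Here $\kappa$ equals a real constant $\kappa_j$ on $I_j$, and $\lambda$ equals a real combination $\lambda_j$ of $\cos\psi$ and $\sin\psi$ on $I_j$. Both vanish on $I_5$, and they are not both identically zero.

Suppose that the derivative of this combination at $\gamma_0$ vanishes in all directions $cz^{2k}$, with $c\in\mathbb C$ and $k\ge0$. Then
$$
\int_{\theta_1}^{\theta_6}(\kappa\Phi-\lambda\Psi)e^{2ik\psi}\,d\psi=0\qquad\textrm{for }k\ge0.
$$
So $\kappa\Phi-\lambda\Psi$ belongs to $H^1$ as a function of $e^{2i\psi}$. It vanishes on an arc, and hence identically.

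Each function $\kappa_j\Phi-\lambda_j\Psi$ also belongs to $H^1$, and it now vanishes on $I_j$. So it vanishes identically, and $|\kappa_j|\mu=|\lambda_j|$ on the whole circle. But $\lambda_j$ has a zero while $\mu>0$. Thus $\kappa_j=0$ and $\lambda_j=0$ for all $j$, a contradiction.

The derivative of $\mathcal P$ therefore maps the even polynomials onto $\R^{12}$.\qed

\medskip
\noindent\textsl{Proof of the Counterexample Theorem:} Let $\gamma^\tau=\gamma_0+\sum\tau_i\gamma_i$ and $\mu^\tau=e^{2\re\gamma^\tau}$, for $\tau$ in a small closed ball. It is enough to find continuous families of tensors $A^\tau$, of the two required kinds, for which $\mu_{A^\tau}$ is as close as we like to $\mu^\tau$ in $C^{0,1/4}$, uniformly in $\tau$.

To see this, define $\tilde\gamma^\tau\in\mathcal H$ by $2\re\tilde\gamma^\tau=\log\mu_{A^\tau}$ and $\im\tilde\gamma^\tau(0)=\im\gamma^\tau(0)$. Since $H$ is bounded on $C^{0,1/4}$, this family is continuous and uniformly close to $\gamma^\tau$. By Lemma \ref{submersion} and Brouwer's theorem, $\mathcal P(\tilde\gamma^\tau)=0$ for some $\tau$. This $\tilde\gamma^\tau$ is admissible, and Lemma \ref{lift} gives the solution. It is a local minimizer by \eqref{coer}.

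\textsl{Part (i).} Consider the energy density
\begin{equation}\label{series}
\sum_{j=1}^Mc_j^{-1}\big(Q_j(\nabla'w_j)+|\partial_3w_j|^2\big),
\end{equation}
where $c_j>0$ and the $Q_j$ are positive definite forms. Use $w_1,\dots,w_{M-1}$ and $w_1+\dots+w_M$ as unknowns. The contact symbol is the minimum of $\sum c_j^{-1}Q_j(\xi)^{1/2}|t_j|^2$ under the condition $\sum t_j=1$. That is,
$$
\frac1{m(\xi)}=\sum_{j=1}^Mc_jQ_j(\xi)^{-1/2}.
$$
Choose $Q_j(\xi(\psi))=\sin^2(\psi-\psi_j)+\sigma^2\cos^2(\psi-\psi_j)$, with $\psi_j=j\pi/M$.

The functions $(\sin^2\psi+\sigma^2\cos^2\psi)^{-1/2}$ have integrals $N_\sigma$ over $(0,\pi)$ that tend to infinity as $\sigma\to0$. They remain bounded away from $\pi\mathbb Z$. After division by $N_\sigma$ they therefore form an approximate identity. Take $c_j=\pi/(MN_\sigma\mu^\tau(\psi_j))$. Then $1/m$ is a Riemann sum for the convolution of this approximate identity with $1/\mu^\tau$.

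The functions $1/\mu^\tau$ are bounded in $C^{0,1/2}$. So we obtain the required approximation by choosing first $\sigma$ small and then $M$ large.

\textsl{Part (ii).} Keep these $M$, $c_j$ and $Q_j$, and let $n=M+2$. For a strain $e$ in $\R^n$ and $1\le j<M$, define vectors in $\R^3$ by
$$
X_j=2(e_{1,j+2},e_{2,j+2},e_{n,j+2}),\qquad X_M=(2e_{1n},2e_{2n},e_{nn})-\sum_{j<M}X_j.
$$
For $\Lambda\ge1$, the form
$$
\sum_{j=1}^Mc_j^{-1}\big(Q_j(X_j^1,X_j^2)+|X_j^3|^2\big)+\Lambda\sum_{a,b\le2}|e_{ab}|^2+\sum_{2<a,b<n}|e_{ab}|^2
$$
is positive definite in $e$, so it defines an elasticity tensor.

Restricted to displacements that depend only on $(x_1,x_2,x_n)$, it defines a system in $\R^3_+$ with $n$ components. By Korn's inequality this system satisfies \eqref{coer}, uniformly in $\Lambda$ and $\tau$. Its solutions also solve the problem in $\R^n_+$, as one sees by integrating test functions over the other variables. Let $m_\Lambda$ be its contact symbol, and let $m$ be that of \eqref{series}.

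If $u^1=u^2=0$, the energy is \eqref{series} with $w_j=u^{j+2}$ for $j<M$ and $\sum w_j=u^n$. Hence $m_\Lambda\le m$. For $|\xi|=1$, the energy in \eqref{symbol} controls
$$
\|V\|_{W^{1,2}}^2+\Lambda\|(V^1,V^2)\|_{L^2}^2,
$$
with a constant independent of $\Lambda$ and $\tau$. This has two consequences.

First, as $\Lambda\to\infty$ the minimizers converge weakly to a function with $V^1=V^2=0$. By lower semicontinuity $m_\Lambda$ increases to $m$. By Dini's theorem the convergence is uniform in $\xi$ and $\tau$.

Second, using the minimizer for $\xi$ as a competitor for a nearby $\xi'$ shows that the $m_\Lambda$ are uniformly Lipschitz on the circle. So $m_\Lambda\to m$ in $C^{0,1/4}$, uniformly in $\tau$.\qed

\section{Appendix 1: Proof of Lemma \ref{exist}.}

For an antiperiodic $W$, let $\Psi[W]$ be the holomorphic function with $\Psi[W](0)=0$ whose real part on the circle is $W''+W$. It is odd and $O(z^3)$. We will choose $W$ with the sign of $\chi$ and such that $\Psi[W]/z^3$ has no zeros. This determines $\gamma$ and $\Phi$. We then adjust five parameters to get the conditions on $Y$.

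\medskip
\textbf{Step 1:} {\sl A function whose zeros all lie on the circle.}

Choose $0<a_1<b_1<c_1<a_2<\dots<c_5<\pi$, and let
$$
P_j=\sin(\theta-a_j)\sin(\theta-b_j)\sin(\theta-c_j).
$$
We have $1/P_j=\sum_t\beta_t/\sin(\theta-t)$, where $t$ runs over $a_j,b_j,c_j$ and the coefficients have the signs $+,-,+$. The function $i/\sin(\theta-t)$ extends holomorphically to the disc, and the real part of its boundary distribution is $\pi(\delta_t-\delta_{t+\pi})$. Since $i/P_j=O(z^3)$, we have $\sum_t\beta_te^{-it}=0$.

It follows that $i/P_j=\Psi[T_j]$, where $T_j$ is antiperiodic and equals $\pi\sum_{t<\theta}\beta_t\sin(\theta-t)$ on $(0,\pi)$. On this interval, $T_j$ is positive in $(a_j,c_j)$ and zero elsewhere. For small $\sigma>0$ put
$$
W_0=T_1+\sigma\sum_{j=2}^5(-1)^{j-1}T_j,\qquad\Psi[W_0]=iS,\qquad S=\frac1{P_1}+\sigma\sum_{j=2}^5\frac{(-1)^{j-1}}{P_j}.
$$
The numerator $S\prod_jP_j=P_2P_3P_4P_5+O(\sigma)$ is a real form of degree $12$ in $(\cos\theta,\sin\theta)$. For small $\sigma$ it has $12$ simple real zeros modulo $\pi$, and therefore no others. So $\Psi[W_0]/z^3$ has no zeros in the open disc. Its zeros on the circle are simple, and it has a simple pole at each of $a_j,b_j,c_j$.

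Choose $\theta_j>c_j$ so close to $c_j$ that $S(\theta_j)$ has the sign $(-1)^{j-1}$. Choose the sign of $\mathcal R$ so that $\chi=(-1)^{j-1}$ immediately to the left of $\theta_j$. Then $W=W_0$ satisfies
\begin{equation}\label{props}
\chi W\ge0,\qquad W=0\textrm{ near the nodes},\qquad-i\chi(\theta_j^-)\Psi[W](z_j)>0.
\end{equation}

\textbf{Step 2:} {\sl There is a smooth $W_2$ satisfying \eqref{props} such that $\Psi[W_2]/z^3$ has no zeros in the closed disc.}

Let $\varrho$ be a mollifier that is positive on $(-1,1)$ and zero elsewhere. Let $W_1$ be the mollification of $W_0$ at a small scale $\sigma_1$. It satisfies \eqref{props}. Use the coordinate $z=e^{iw}$, $\im w\ge0$. Near a pole $t$ of $S$ with residue $\beta$,
$$
\Psi[W_1]=\frac{i\beta}{\sigma_1}\,\mathcal C\Big(\frac{w-t}{\sigma_1}\Big)+O(1),\qquad\mathcal C(w)=\int\frac{\varrho(s)}{w-s}\,ds.
$$
The imaginary part of $\mathcal C$ is negative in the open upper half plane and on $(-1,1)$. Its real part is non-zero on the rest of the real line. As $\mathcal C(w)\sim1/w$ at infinity, we get $|\mathcal C(w)|\ge c/(1+|w|)$. So for small $\sigma_1$, the function $\Psi[W_1]$ has no zeros in fixed neighbourhoods of the poles.

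Away from the poles, $\Psi[W_1]$ is holomorphic across the circle and purely imaginary on it, and it converges to $\Psi[W_0]$ as $\sigma_1\to0$. Thus the only zeros of $\Psi[W_1]/z^3$ in the closed disc are simple zeros at finitely many real points $w=s_l$, none of which is a node. Near them $\Psi[W_1]=i\lambda_l(w-s_l)+O(|w-s_l|^2)$, with $\lambda_l$ real and non-zero.

Choose a smooth antiperiodic $\tilde W$ with $\chi\tilde W\ge0$ that vanishes near the nodes, is real analytic near each $s_l$, and satisfies $\lambda_l(\tilde W''+\tilde W)(s_l)<0$. Then $\Psi[\tilde W]$ is holomorphic near $s_l$. For $W_2=W_1+\sigma_2\tilde W$, the zero at $s_l$ moves to a point with
$$
\im w=\sigma_2\lambda_l^{-1}(\tilde W''+\tilde W)(s_l)+O(\sigma_2^2)<0.
$$
This point is outside the closed disc. So $W_2$ has the required properties when $\sigma_2>0$ is small.

\medskip
\textbf{Step 3:} {\sl The singularities at the nodes.}

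For small $\eta_1,\dots,\eta_5>0$ let
$$
W=W_2+\sum_{j=1}^5\eta_jW_j^*,\qquad W_j^*=\chi\,|\sin(\theta-\theta_j)|^{3/2}\prod_{k\ne j}\sin^4(\theta-\theta_k).
$$
Then $W=W'=0$ at the nodes, and $\chi W>0$ elsewhere.

Write $s=\theta-\theta_j$. Near $\theta_j$, the function $(W_j^*)''+W_j^*$ is a positive multiple of $\chi|s|^{-1/2}$ plus a $C^{0,1/2}$ function. Away from $\theta_j+\pi\mathbb Z$ it is $C^{0,1/2}$. We have
$$
(1-e^{is})^{-1/2}=|s|^{-1/2}e^{i\pi\sgn(s)/4}(1+O(s)).
$$
By the last condition in \eqref{props}, the real part of $\Psi[W_2](z_j)(1-z/z_j)^{-1/2}$ therefore has a singularity of the same kind and sign. By Privalov's theorem, near $z_j$ in the closed disc,
$$
\Psi[W_j^*]=k_j\Psi[W_2](z_j)(1-z/z_j)^{-1/2}+(\textrm{a }C^{0,1/2}\textrm{ function}),\qquad k_j>0.
$$
Hence $\Psi=\Psi[W]$ satisfies
\begin{equation}\label{local}
\Psi=\Psi[W_2](z_j)\Big(1+k_j\eta_j(1-z/z_j)^{-1/2}+O\big(|z-z_j|+|\eta|\big)\Big).
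\end{equation}
The argument of $(1-z/z_j)^{-1/2}$ lies in $[-\pi/4,\pi/4]$. So $\Psi$ has no zeros in fixed neighbourhoods of the points $\pm z_j$. Elsewhere $\Psi/z^3$ is close to $\Psi[W_2]/z^3$.

Thus $\Psi/(z^3\rho)$ is even, $C^{0,1/2}$ and without zeros in the closed disc. It equals $e^{-\gamma}$ for some $\gamma\in\mathcal H\cap C^{0,1/2}$. This $\gamma$ satisfies all the conditions on $W$ and $\Psi$ in Definition \ref{adm}.

\medskip
\textbf{Step 4:} {\sl The conditions on $Y$.}

We have $\Phi=-i\mathcal R/\Psi$, and $\mathcal R$ has the sign of $-\chi(\theta_j^-)s$ near $\theta_j$. By \eqref{props} and \eqref{local} there are $d_j>0$ and $s_0>0$, independent of $\eta$, such that
$$
\Phi=\frac{d_j}s\cdot\frac{1+O(s)}{1+k_j\eta_j|s|^{-1/2}e^{i\pi\sgn(s)/4}+O(|s|+|\eta|)}\qquad\textrm{for }0<|s|\le s_0.
$$
Taking $s_0$ small, we see that $\re\Phi$ has the sign of $s$ in this range. The condition on $\Phi$ in Definition \ref{adm}(3) also follows. Outside these neighbourhoods of the nodes, $\Phi$ is bounded uniformly in $\eta$. Splitting the integral at $|s|=\eta_j^2$ gives
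$$
\int_{\theta_j}^{\theta_j\pm s_0}\re\Phi\,d\theta=2d_j\log\frac1{\eta_j}+O\Big(1+|\eta|\log\frac1{\eta_j}\Big).
$$

Let $X$ be large, and take $\eta_j=\exp(-(X+t_j)/(2d_j))$ with $|t_j|\le X/2$. Then both integrals equal $X+t_j+O(1)$. Let $Y^*$ be the primitive of $\re\Phi$ that vanishes at $\theta_1+s_0$. There is $C_0$, independent of $X$ and $t$, such that
$$
|Y^*(\theta_j)+X+t_j|\le C_0,
$$
and $|Y^*|\le C_0$ outside the $s_0$-neighbourhoods of the nodes.

For $X>2C_0$, the map $t\mapsto(Y^*(\theta_j)+X+t_j)_j$ is continuous from $[-C_0,C_0]^5$ to itself. At a fixed point we have $Y^*(\theta_j)=-X$ for all $j$. Then $Y=Y^*+X$ vanishes at all the nodes. It is positive near them by the sign of $\re\Phi$, and positive elsewhere because $X>C_0$. So $\gamma$ is admissible.\qed

\section{Appendix 2: Elastic Materials with a Non-convex Symbol.}

For $0<\sigma<1$, consider the elasticity tensor in $\R^3$ with energy density
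$$
|e_{12}|^2+|e_{33}|^2+|2e_{13}-e_{11}|^2+|2e_{23}-e_{22}|^2+\sigma|e|^2.
$$
The competitor $V=e^{-\sqrt\sigma t}(1,0,1)$ in \eqref{symbol} gives $m(1,0)\le C\sqrt\sigma$. By symmetry $m(0,1)\le C\sqrt\sigma$.

For $\xi=(1,1)$, put $S=V^1+V^2$. The energy controls the $L^2$ norms of $S$, $(V^3)'$ and $2iV^3+S'$, uniformly in $\sigma$. Test the last of these with some $\phi\in C_c^\infty(0,1)$ of integral one. This bounds $\int V^3\phi$, and hence $V^3(0)=1$, by a constant times the square root of the energy. So $m(1,1)\ge c>0$, and $m$ is not convex for small $\sigma$.

The elasticity tensors in $\R^3$ form a connected set. Those with a convex symbol form a relatively closed subset, which is non-empty and, by this example, proper. So that subset is not relatively open. Since it is contained in the open set $\mathcal G$, there are elasticity tensors in $\mathcal G$ whose symbol is not convex.

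\end{document}
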